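\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\title[Vortex sheets from the Gross--Pitaevskii system]{Vortex sheets with surface tension as a limit of the Gross--Pitaevskii system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ass}[Thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
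\newcommand{\sP}{\mathsf{P}}
\newcommand{\wt}{\langle \hat z\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{abstract}
Two immiscible Bose--Einstein condensates are expected to behave at large scales like two incompressible ideal fluids, separated by a vortex sheet with surface tension. The rigorous results in this direction concern minimizers of the energy or one-dimensional walls. We prove the dynamical statement in every dimension $d\geq 2$. Each smooth potential flow of the two-fluid Euler equations with surface tension on the torus, with connected phases, is the limit of solutions of the Gross--Pitaevskii system with well-prepared data, for as long as it remains smooth. The flow may be Kelvin--Helmholtz or Rayleigh--Taylor unstable. The same proof derives capillary water waves from the cubic--quintic Schr\"odinger equation.
\end{abstract}

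\maketitle
\tableofcontents

\section{Introduction}
This paper derives the motion of an interface between ideal fluids from a class of nonlinear Schr\"odinger systems (see Section \ref{sec:model}). These systems are Hamiltonian, so no dissipation restores the profile of the interface when the flow strains it. Moreover, the two fluids slip past each other inside the transition layer. We begin with the two equations that motivate this work.

\subsection{The physical models}
We work on $\T^d=(\R/2\pi\Z)^d$ with $d\geq2$. The external potentials $V_j(t,x)$ are real and smooth, and $\hbar>0$ is small.

\subsubsection*{Immiscible condensates}
A mixture of two condensates is described by the Gross--Pitaevskii system
\begin{equation}\label{GP}
i\hbar\partial_t\psi_j=-\frac{\hbar^2}2\Delta\psi_j+V_j\psi_j+\frac1{\hbar^2}\Big(g_{j1}|\psi_1|^2+g_{j2}|\psi_2|^2-\sqrt{g_{jj}}\Big)\psi_j,\qquad j=1,2.
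\end{equation}
We assume $g_{11},g_{22}>0$ and the immiscibility condition $g_{12}=g_{21}>\sqrt{g_{11}g_{22}}$. The constants $\sqrt{g_{jj}}$ can be removed by a change of phase. The two species tend to occupy disjoint regions, with densities $\varrho_j=g_{jj}^{-1/2}$, separated by a wall of width $\hbar^2$.

\subsubsection*{Quantum droplets}
The cubic--quintic equation
\begin{equation}\label{CQ}
i\hbar\partial_t\psi_1=-\frac{\hbar^2}2\Delta\psi_1+V_1\psi_1+\frac1{2\hbar^2}\Big(1-4|\psi_1|^2+3|\psi_1|^4\Big)\psi_1
\end{equation}
describes a liquid of density $\varrho_1=1$ which coexists with vacuum.

In the variables $x/\hbar^2$ and $t/\hbar^3$, the parameter $\hbar$ disappears from both equations, apart from the external potential. So the limit $\hbar\to0$ describes a fixed equation at large scales and for long times. In this scaling, inertia and capillarity have the same size.

\subsection{The two-fluid Euler equations}
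Let $I=\{1,2\}$ for \eqref{GP} and $I=\{1\}$ for \eqref{CQ}. In the expected limit, a hypersurface $\Gamma_t$ separates two regions $\Omega_1(t)$ and $\Omega_2(t)$. Let $n$ be its unit normal pointing into $\Omega_2$, and let $\sH=\Div_\Gamma n$ be its mean curvature. For $j\in I$, fluid $j$ has velocity $v_j=\nabla\Phi_j$ and pressure $P_j$, and
\begin{equation}\label{Euler}
\left\{\begin{aligned}
&\Delta\Phi_j=0,\qquad P_j=-\varrho_j\big(\partial_t\Phi_j+\tfrac12|v_j|^2+V_j\big)&&\text{in }\Omega_j(t),\\
&v_j\cdot n=\text{normal velocity of }\Gamma_t&&\text{on }\Gamma_t,\\
&P_1-P_2=\sigma\sH&&\text{on }\Gamma_t.
\end{aligned}\right.
\end{equation}
The surface tension $\sigma>0$ is the energy per unit area of a flat wall. For $I=\{1,2\}$ the tangential velocity may jump across $\Gamma_t$, which is then a vortex sheet. For $I=\{1\}$ we set $P_2=0$, and \eqref{Euler} is the capillary water wave problem. Local well-posedness is known in various geometries, see \cite{AM,CS,La,SZ}.

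Physicists use \eqref{Euler} to predict the Kelvin--Helmholtz and Rayleigh--Taylor instabilities of condensates \cite{Ta,Sa}, and they treat the solutions of \eqref{CQ} as drops of a capillary liquid \cite{JR,NMT}. The problem is to justify this description.

\subsection{Known results on sharp interface limits}
\subsubsection*{Static and one-dimensional results}
Aftalion and Royo-Letelier \cite{AR}, Goldman and Royo-Letelier \cite{GR}, and Goldman and Merlet \cite{GM} obtained perimeter functionals as $\Gamma$-limits of the energy of a mixture. One-dimensional walls were constructed and shown to be stable in \cite{ABCP,CPP}. The radial ground states of \eqref{CQ} are studied in \cite{KOPV,LR}. For planar interfaces in general Euler--Korteweg fluids, see \cite{BDDJ}.

\subsubsection*{Dynamical results}
Without an interface, the passage from Schr\"odinger equations to Euler equations is classical: see Grenier \cite{Gr}, Lin and Zhang \cite{LZ} for systems, and Chiron and Rousset \cite{CR} for the layer along a fixed boundary. Moving interfaces have mostly been derived from dissipative models, such as the Allen--Cahn and Cahn--Hilliard equations \cite{dMS,ABC} and their couplings with viscous fluids \cite{AL,AFM}. The closest conservative results that we know are those of Jerrard \cite{J} and del Pino, Jerrard and Musso \cite{dPJM} on semilinear wave equations. There the limit is a timelike minimal surface, and no fluid is involved.

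As far as we know, \eqref{Euler} had not been derived from \eqref{GP} or \eqref{CQ}, even for short times and analytic data.

\section{New results: curved and moving interfaces}
\subsection{Smooth interface flows}
\begin{Def}\label{def:flow}
A \emph{configuration} on $[0,T]$ is a pair $D=(\gamma,\Phi)$ of the following kind.
\begin{itemize}
\item $\gamma(t,\cdot)$ is a smooth family of embeddings of a nonempty closed $(d-1)$-manifold $\Sigma$ into $\T^d$. The complement of $\Gamma_t=\gamma(t,\Sigma)$ is the disjoint union of two open sets $\Omega_1(t),\Omega_2(t)$, which move continuously and both have boundary $\Gamma_t$. For $j\in I$, $\Omega_j(t)$ is connected.
\item For $j\in I$, $\Phi_j$ is the sum of a linear function $c_j\cdot x$ and a smooth function on $[0,T]\times\T^d$.
\end{itemize}
It is a \emph{smooth interface flow} if it solves \eqref{Euler}. We call $\hbar$ \emph{admissible} if $c_j\in\hbar\Z^d$ for all $j\in I$.
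\end{Def}
The values of $\Phi_j$ outside $\Omega_j$ are an arbitrary smooth extension. Admissibility is the quantization of circulation, and it is no restriction when the $c_j$ vanish.

\subsection{Statement of the results}
To a wave function we associate its densities, its currents and its internal energy:
\[
\rho_j=|\psi_j|^2,\qquad J_j=\hbar\,\mathrm{Im}(\overline{\psi_j}\nabla\psi_j),\qquad
e=\frac12\sum_{j\in I}|(\hbar\nabla-iv_j)\psi_j|^2+\frac{F(\rho)}{\hbar^2}.
\]
Here $F$ is the interaction energy, given in Subsection \ref{sec:examples}. The constant $\sigma$ is defined in \eqref{sigma} and depends only on $F$.

\begin{Thm}[Vortex sheets]\label{thm:GP}
Take a smooth interface flow on $[0,T]$ with $I=\{1,2\}$, and an integer $m>d/2$. There are $\kappa,\hbar_0,C>0$ and smooth functions $\Psi_0^\hbar$ with the following property. If $\hbar\leq\hbar_0$ is admissible and $\|\psi(0)-\Psi^\hbar_0\|_{H^m}\leq\hbar^\kappa$, then the solution of \eqref{GP} exists in $C([0,T];H^m)$, and for all $t\leq T$, $j\in I$ and $\zeta\in C^1(\T^d)$,
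\begin{gather}
\|\rho_j(t)-\varrho_j\mathbf 1_{\Omega_j(t)}\|_{L^1}+\|J_j(t)-\varrho_jv_j(t)\mathbf 1_{\Omega_j(t)}\|_{L^1}\leq C\hbar^2,\label{conv1}\\
\Big|\int_{\T^d}e(t)\,\zeta-\sigma\int_{\Gamma_t}\zeta\Big|\leq C\hbar^2\|\zeta\|_{C^1}.\label{conv2}
\end{gather}
\end{Thm}

\begin{Thm}[Water waves]\label{thm:CQ}
The same statement holds for \eqref{CQ} and smooth interface flows with $I=\{1\}$. In this case $\sigma=1/4$.
\end{Thm}

There is no assumption of smallness, symmetry or analyticity. The velocity jump, the density ratio and the sign of the Rayleigh--Taylor coefficient are arbitrary. On the other hand, the data are prepared to high order. We do not claim convergence for data that only have the right limit and the right energy.

\section{Ideas of the proof}
\subsection{One velocity field for each phase}
From now on $\eps=\hbar^2$. The total velocity of the mixture has a gradient of size $1/\eps$ in the wall, so an energy modulated by this velocity would only give a growth factor $e^{Ct/\eps}$. Instead, we give each species its own velocity field on the whole torus. We construct approximate solutions
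\[
\Psi_j=a_je^{i\phi_j/\hbar},\qquad a_j>0,
\]
in which every $\nabla\phi_j$ is close to a smooth field. The vortex sheet appears only because the two supports separate in the limit.

\subsection{Sketch of the proof}
The general scheme is that of de Mottoni and Schatzman \cite{dMS} and Alikakos, Bates and Chen \cite{ABC}: one builds an approximate solution of high order, and controls the linearized equation. We use the second variation of the energy, as in \cite{CR,dPJM}, and its amplitude part is handled as in Chen's spectral estimate \cite{Chen}.

Two further points are needed. First, we compute the energy in a frame that follows the wall, and we transport the density perturbation as a density and the phase perturbation as a scalar. The terms of size $1/\eps$ then drop out of its time derivative. Second, each fluid slips relative to this frame. This produces an indefinite term, which is responsible for the Kelvin--Helmholtz instability and is formally of size $\eps^{-1/2}$. It has the structure of a Jacobian, and after an integration by parts the surface tension controls it.

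\subsubsection*{Outline}
Section \ref{sec:model} introduces a model that contains \eqref{GP} and \eqref{CQ}. Section \ref{sec:app} constructs the approximate solutions. Section \ref{sec:lin} proves the bound on the linearized flow, which is the main step. Section \ref{sec:nl} treats the nonlinear equation, and Section \ref{sec:cons} deduces Theorems \ref{thm:GP} and \ref{thm:CQ}. Appendix \ref{app:wall} checks our assumption on the wall for \eqref{GP}, and Appendix \ref{app:lin} solves the linearization of \eqref{Euler}.

\section{The abstract model}\label{sec:model}
\subsection{The equation}
Let $I=\{1\}$ or $\{1,2\}$, and let $F:\R^I\to\R$ be smooth, with partial derivatives $F_j$ and $F_{jk}$. We study
\begin{equation}\label{NLS}
i\hbar\partial_t\psi_j=-\frac\eps2\Delta\psi_j+V_j\psi_j+\frac1\eps F_j(|\psi|^2)\psi_j,\qquad j\in I.
\end{equation}
In the argument of $F$, squares are taken componentwise. We set $W(a)=F(a^2)$ for $a\in\R^I$, and
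\[
M(a)=\tfrac12\nabla^2W(a)=\big(F_j(a^2)\delta_{jk}+2F_{jk}(a^2)a_ja_k\big)_{j,k}.
\]
The two pure states are $A_k=\sqrt{\varrho_k}\,e_k$ for $k\in I$, with $A_2=0$ if $I=\{1\}$.

\subsection{Assumptions}
\begin{Ass}[Pure states]\label{ass:wells}
For $k=1,2$, at the point $A_k^2$ we have $F=0$ and $F_j>0$ for $j\in I\setminus\{k\}$. If $k\in I$, we also have $F_k=0$ and $\chi_k:=F_{kk}>0$ there.
\end{Ass}
In particular the matrices $M(A_k)$ are diagonal and positive.
\begin{Ass}[Wall]\label{ass:wall}
There is a solution $U:\R\to(0,\infty)^I$ of $U_j''=2F_j(U^2)U_j$ with $U(-\infty)=A_1$ and $U(+\infty)=A_2$. The operator $\cL=-\frac12\partial_z^2+M(U)$ is nonnegative on $L^2(\R;\R^I)$, with kernel $\R U'$.
\end{Ass}
The pure states are hyperbolic equilibria, so $U$ converges exponentially fast, with all derivatives. We have $\frac12|U'|^2=W(U)$, and we define
\begin{equation}\label{sigma}
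\sigma=\int_\R|U'|^2dz=\int_\R\big(\tfrac12|U'|^2+W(U)\big)dz.
\end{equation}
The essential spectrum of $\cL$ is positive. Hence
\begin{equation}\label{gap}
\langle\cL u,u\rangle\geq c\|u\|_{H^1(\R)}^2\qquad\text{if }u\perp U'.
\end{equation}
The \emph{full side} of species $1$ is $z<0$ and its \emph{empty side} is $z>0$. For species $2$ the sides are reversed. Let $\omega_j=U_j'/U_j$. On the empty side, $U_j$ is a decaying solution of a linear equation whose coefficient $2F_j(U^2)$ has a positive limit. So $\omega_j$ has a nonzero limit there. Since $\omega_j'+\omega_j^2=2F_j(U^2)$, all derivatives of $\omega_j$ are bounded.

\subsection{Examples}\label{sec:examples}
\begin{itemize}
\item \textbf{The mixture.} System \eqref{GP} corresponds to
\[
F(\rho)=\tfrac12\big(\sqrt{g_{11}}\rho_1+\sqrt{g_{22}}\rho_2-1\big)^2+\big(g_{12}-\sqrt{g_{11}g_{22}}\big)\rho_1\rho_2.
\]
Assumption \ref{ass:wells} is immediate. For Assumption \ref{ass:wall}, see Appendix \ref{app:wall}.
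\item \textbf{The droplet.} Equation \eqref{CQ} corresponds to $F(\rho)=\frac12\rho(1-\rho)^2$. The wall is $U=(1+e^{2z})^{-1/2}$, and $\sigma=1/4$. Since $U'<0$, zero is the lowest eigenvalue of $\cL$ and it is simple.
\end{itemize}

\section{Approximate solutions}\label{sec:app}
For $a_j>0$ and real $\phi_j$, put $\mu_j=-(\partial_t\phi_j+\frac12|\nabla\phi_j|^2+V_j)$ and
\begin{equation}\label{RS}
R_j=-\frac{\eps^2}2\frac{\Delta a_j}{a_j}+F_j(a^2)-\eps\mu_j,\qquad
S_j=2(\partial_t+\nabla\phi_j\cdot\nabla)\log a_j+\Delta\phi_j.
\end{equation}
When $\Psi_j=a_je^{i\phi_j/\hbar}$ is inserted in \eqref{NLS}, the right side minus the left side equals
\begin{equation}\label{error}
\big(\eps^{-1}R_j-\tfrac{i\hbar}2S_j\big)\Psi_j.
\end{equation}
We first expand around an arbitrary configuration, allowing a few defects. We then perturb the configuration to cancel them.

\subsection{The profile equations}
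Let $\cP_j$ be the space of smooth functions of $(t,y,z)\in[0,T]\times\Sigma\times\R$ which, together with each derivative, decay exponentially on the full side of species $j$ and grow at most polynomially on its empty side. For example $\omega_j\in\cP_j$.

\begin{Lem}\label{lem:ode}
Let $g_j\in\cP_j$ for $j\in I$. There are $\alpha_j,\beta_j\in\cP_j$ and smooth functions $\mathsf p,\mathsf k_j$ of $(t,y)$, depending linearly on $g$, such that
\[
U_j^{-1}\big(\cL(U\alpha)\big)_j+g_j=\mathsf p\,\omega_j,\qquad U_j^{-2}\partial_z(U_j^2\partial_z\beta_j)+g_j=2\mathsf k_j\omega_j.
\]
Here $U\alpha=(U_j\alpha_j)_j$.
\end{Lem}
\begin{proof}
We write the argument for $j=1$. Since $\omega_1$ has a negative limit at $+\infty$, the map
\begin{equation}\label{tail}
g\mapsto U_1^{-2}(z)\int_z^\infty U_1^2g
\end{equation}
preserves polynomial growth on $z\geq0$. We have $\int2U_1^2\omega_1=-\varrho_1$, so we can choose $\mathsf k_1$ such that $U_1^2(2\mathsf k_1\omega_1-g_1)$ has integral zero. We integrate twice from $-\infty$ to define $\beta_1$. By \eqref{tail} and the equation, $\beta_1\in\cP_1$.

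Next choose $\mathsf p=\sigma^{-1}\int Ug\cdot U'$. Then $\mathsf pU'-Ug$ is orthogonal to $U'$ and decays exponentially at both ends. Let $u\perp U'$ solve $\cL u=\mathsf pU'-Ug$. It decays exponentially with its derivatives, because $M(A_k)>0$. Put $\alpha_j=u_j/U_j$. The equation becomes
\[
-\tfrac12U_1^{-2}\partial_z(U_1^2\partial_z\alpha_1)=\mathsf p\,\omega_1-g_1-2\sum_kF_{1k}(U^2)U_ku_k,
\]
and $U_1^2\partial_z\alpha_1=U_1\partial_zu_1-U_1'u_1$ tends to $0$ at $+\infty$. So \eqref{tail} gives $\alpha_1\in\cP_1$. Derivatives in $(t,y)$ commute with the construction.
\end{proof}

\subsection{Expansion around a configuration}
Fix a configuration $D$. Let $s$ be the signed distance to $\Gamma_t$, positive in $\Omega_2$. Near $\Gamma_t$ we write $x=\gamma(t,y)+s\,n(t,y)$, $n=\nabla s$ and $z=s/\eps$. We look for formal series
\begin{equation}\label{ansatz}
a_j=U_j(z)\exp\big(\Lambda_j(t,x)+\alpha_j(t,y,z)\big),\qquad \phi_j=\Phi_j(t,x)+\eps\beta_j(t,y,z),
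\end{equation}
where $\Lambda_j=\sum_{k\geq1}\eps^k\Lambda_j^k$, and likewise for $\alpha_j$ and $\beta_j$. The $\Lambda_j^k$ are smooth on $[0,T]\times\T^d$, and $\alpha_j^k,\beta_j^k\in\cP_j$.

Call a smooth function of $(t,x)$ \emph{outer}, and an element of $\cP_j$ \emph{inner}. The product of an outer and an inner function is expanded by Taylor's formula in $s=\eps z$, and this gives a series of inner functions. For $k\neq j$, the series $a_k^2$ is inner for species $j$, since it contains the factor $U_k^2$. The same is true of $a_j^2-\varrho_je^{2\Lambda_j}$. Therefore $R_j$ and $\eps S_j$ are power series in $\eps$, each coefficient of which is an outer function plus an inner function. We write $\bar\mu_j=-(\partial_t\Phi_j+\frac12|\nabla\Phi_j|^2+V_j)$, $\iota_1=1$ and $\iota_2=-1$.

\begin{Lem}\label{lem:formal}
The series \eqref{ansatz} can be chosen so that, formally,
\begin{equation}\label{defects}
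R_j=\eps\,\sP(t,y)\,\omega_j,\qquad \eps S_j=\eps\,\sC_j(t,x)+2\sK_j(t,y)\,\omega_j,
\end{equation}
where $\sC_j,\sK_j,\sP$ are power series in $\eps$ with leading terms
\begin{equation}\label{leading}
\sC_j^0=\Delta\Phi_j,\qquad \sK_j^0=(\partial_ts+\partial_n\Phi_j)|_\Gamma,\qquad 2\sigma\sP^0=\sum_{j\in I}\iota_j\varrho_j\bar\mu_j|_\Gamma-\sigma\sH.
\end{equation}
If $D$ depends smoothly on a parameter, so do all coefficients. Moreover, with $a^1_j=U_j(\Lambda_j^1|_\Gamma+\alpha_j^1)$,
\begin{equation}\label{balance}
\int_\R\big(dM(U)[a^1]-\diag(\bar\mu_j|_\Gamma)\big)U'\cdot U'\,dz=0.
\end{equation}
\end{Lem}
\begin{proof}
The outer parts of $R_j$ and $S_j$ are
\[
-\tfrac{\eps^2}2(\Delta\Lambda_j+|\nabla\Lambda_j|^2)+F_j(e^{2\Lambda_j}A_j^2)-\eps\bar\mu_j
\quad\text{and}\quad
\sC_j:=2(\partial_t+\nabla\Phi_j\cdot\nabla)\Lambda_j+\Delta\Phi_j.
\]
Since $\chi_j>0$, there is a unique series $\Lambda_j$ for which the first one vanishes. It starts with $\Lambda_j^1=\bar\mu_j/(2\varrho_j\chi_j)$.

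Consider the inner parts. At order $0$, that of $R_j$ vanishes by the equation of $U$, and that of $\eps S_j$ is $2\sK_j^0\omega_j$. At order $k\geq1$, the inner part of $R_j$ is $U_j^{-1}(\cL(U\alpha^k))_j$ plus an element of $\cP_j$ determined by $\Lambda$ and by the $\alpha^l,\beta^l$ with $l<k$. The inner part of $\eps S_j$ is $U_j^{-2}\partial_z(U_j^2\partial_z\beta_j^k)$ plus an element of $\cP_j$ determined by the same functions and by $\alpha^k$. Lemma \ref{lem:ode} gives first $(\alpha^k,\sP^{k-1})$ and then $(\beta^k,\sK^k)$. Each step uses only derivatives, products, restrictions to $\Gamma$ and fixed linear operations in $z$. This gives the smooth dependence on parameters.

Multiplied by $U_j$, the equation at order $1$ for $R_j$ reads
\begin{equation}\label{order1}
\cL a^1-\tfrac12\sH U'-\diag(\bar\mu_j|_\Gamma)U=\sP^0U'.
\end{equation}
The function $a^1$ is bounded with its derivatives. We pair \eqref{order1} with $U'$ and use $\int U_jU_j'=-\iota_j\varrho_j/2$ to obtain $\sP^0$. Finally we differentiate \eqref{order1} in $z$ and pair it with $U'$. Since $\int U''\cdot U'=0$ and $dM=\frac12\nabla^3W$ is symmetric, we get \eqref{balance}.
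\end{proof}

\subsection{Cancelling the defects}
Write $\mathsf d^l[D]=(\sC_j^l,\sK_j^l,\sP^l)$. From now on we fix a smooth interface flow $(\gamma,\Phi)$ and an integer $K\geq10$.

\begin{Prop}\label{prop:defects}
There are configurations $D_\eps=(\gamma^\eps,\Phi^\eps)$, polynomial in $\eps$, with $\gamma^0=\gamma$, $\nabla\Phi^0=\nabla\Phi$ and the same vectors $c_j$, such that
\begin{equation}\label{total}
\sum_{l\leq K}\eps^l\,\mathsf d^l[D_\eps]=O(\eps^{K+1})
\end{equation}
with all derivatives. For the components $\sC_j$, this is asserted on the closure of the unperturbed domain $\Omega_j(t)$.
\end{Prop}
\begin{proof}
By \eqref{leading} and \eqref{Euler}, the sum is $O(\eps)$ for $D_\eps=(\gamma,\Phi)$. Suppose that it equals $\eps^k\mathsf e+O(\eps^{k+1})$ for some $k\geq1$. Adding $\eps^khn$ to $\gamma^\eps$ and $\eps^k\varphi_j$ to $\Phi_j^\eps$ changes $\mathsf e$ by the linearization of \eqref{leading}. So we have to solve a system
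\begin{equation}\label{linEuler}
\left\{\begin{aligned}
\Delta\varphi_j&=f_j&&\text{in }\Omega_j,\\
\partial_n\varphi_j-D_jh-(\Div_\Gamma v_j)h&=g_j&&\text{on }\Gamma,\\
-\textstyle\sum_{j\in I}\iota_j\varrho_jD_j\varphi_j+\sigma\Delta_\Gamma h+b h&=g&&\text{on }\Gamma.
\end{aligned}\right.
\end{equation}
Here $b$ is a smooth function, and $D_j=\partial_t+v_j\cdot\nabla$ is tangent to the interface in space-time. We used $\partial_n^2\Phi_j=-\Div_\Gamma v_j$. By Lemma \ref{lem:linEuler}, there is a smooth solution if $I=\{1\}$. If $I=\{1,2\}$, there is one provided that
\begin{equation}\label{compat}
\int_{\Omega_1}f_1+\int_{\Omega_2}f_2=\int_\Gamma(g_1-g_2)\qquad\text{for all }t.
\end{equation}

We arrange \eqref{compat} beforehand by adjusting the mean pressure. For a function $\lambda(t)$, consider the shift $\Phi_j\mapsto\Phi_j-\lambda/\varrho_j$, $j=1,2$. For every configuration, it leaves $\mathsf d^0$ unchanged and adds $\lambda''/(\varrho_j^2\chi_j)$ to $\sC_j^1$. The equation that determines $\sK_j^1$ is
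\[
U_j^{-2}\partial_z(U_j^2\partial_z\beta_j^1)+2z\omega_j\,\partial_n(\partial_ts+\nabla s\cdot\nabla\Phi_j)|_\Gamma+2\sK_j^0\partial_z\alpha_j^1=2\sK_j^1\omega_j.
\]
Hence the shift does not change $\sK_j^1$ when $\sK_j^0=0$, which is the case at $\eps=0$. Now apply the shift with $\eps^{k-1}\lambda$ to $D_\eps$. The sum in \eqref{total} remains $O(\eps^k)$. The $\sK_j$ components of $\mathsf e$ are unchanged, and its $\sC_j$ components increase by $\lambda''/(\varrho_j^2\chi_j)$. Since $\sum_j|\Omega_j|/(\varrho_j^2\chi_j)>0$, a suitable $\lambda$ gives \eqref{compat}. We conclude by induction on $k$.
\end{proof}

\subsection{The approximate solution}
From here to the end of Section \ref{sec:nl}, the symbols $\Gamma,s,y,z,n$ refer to $D_\eps$. Constants may depend on the flow and on $K$, but not on $t$ or $\eps$, and $\eps$ is small. Choose $\delta_0>0$ so that $(y,s)$ are uniformly smooth coordinates on $\{|s|\leq3\delta_0\}$.

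Let $B$ be a vector field, bounded in $C^\infty$, which equals $\partial_t\gamma^\eps(t,y)+s\,\partial_tn(t,y)$ for $|s|\leq2\delta_0$. In that region $D_B=\partial_t+B\cdot\nabla$ is the time derivative at fixed $(y,s)$. The Euclidean metric has the form $ds^2+g_{t,s}(dy,dy)$, and its time derivative is $\nabla B+\nabla B^T$. Therefore
\begin{equation}\label{frame}
D_Bs=0,\qquad(\nabla B+\nabla B^T)n=0\qquad\text{for }|s|\leq2\delta_0.
\end{equation}

Let $Z=(\log\eps)^2$, so that $e^{-cZ}=O(\eps^\infty)$. Let $\vartheta\in C_c^\infty((-2,2);[0,1])$ equal $1$ on $[-1,1]$. Set $\hat z=\int_0^z\vartheta(\tau/Z)\,d\tau$, extended by a constant on each side of the wall, and $\wt=1+|\hat z|$. Then $D_B\hat z=0$ on $\T^d$. We truncate the series of Lemma \ref{lem:formal} for $D_\eps$ at order $K$, and define
\[
\ell_j=\Lambda_j+\vartheta(z/Z)\alpha_j,\quad a_j=U_j(\hat z)e^{\ell_j},\quad\phi_j=\Phi_j^\eps+\eps\vartheta(z/Z)\beta_j,\quad\Psi_j=a_je^{i\phi_j/\hbar}.
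\]
For admissible $\hbar$, $\Psi$ is a smooth function on the torus. Let $\cV_j$ be the set of points on the empty side of species $j$ at distance at least $\eps Z$ from $\Gamma$.

We write $f=\cO(g)$ if $(\eps\nabla)^\nu f$ and $(\eps\nabla)^\nu D_Bf$ are $O(g)$ for every multi-index $\nu$. The exponent in a factor $\wt^C$ may depend on $\nu$.

\begin{Def}
A matrix field $A$ is \emph{balanced} if it is uniformly bounded and $A=A^0(t,y,z)+O(\eps\wt^C)$ for $|z|\leq Z$, where $A^0$ is uniformly bounded and $\int_\R A^0U'\cdot U'dz=0$.

A vector field $b$ is \emph{almost tangential} if it is uniformly bounded and $b=b^0+O(\eps\wt^C)$ for $|z|\leq2Z$, where $b^0$ is uniformly bounded in $C^1(\{|s|\leq\delta_0\})$ and $b^0\cdot n=0$.
\end{Def}

\begin{Prop}\label{prop:app}
The approximate solution has the following properties.
\begin{enumerate}
\item[(a)] $\ell_j$ and $\nabla_{t,x}(\phi_j-\Phi^\eps_j)$ are $\cO(\eps\wt^C)$, and their products with $a_j$ are $\cO(\eps)$. Also $\eps\nabla\log a_j=\cO(1)$, and $a_j=\cO(\eps^\infty)$ on $\cV_j$.
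\item[(b)] Outside $\cV_j$, $R_j$ and $S_j$ are $\cO(\eps^{K-1})$. On $\cV_j$, $R_j$ and $\eps S_j$ are $\cO(1)$, and $R_j\geq-C/Z$.
\item[(c)] The field $M^1=\eps^{-1}\big(M(a)-M(U(\hat z))\big)-\diag(\mu_j)$ is balanced, and so is $D_BM^1$.
\item[(d)] The fields $b_j=\nabla\phi_j-B$ and $\dot b_j=D_Bb_j-(b_j\cdot\nabla)B$ are almost tangential.
\end{enumerate}
\end{Prop}
\begin{proof}
(a) This follows from the definitions, because $U_j$ times an element of $\cP_j$ decays exponentially at both ends.

(b) For $|z|\leq Z$, the quantities $R_j$ and $\eps S_j$ are smooth functions of $(t,y,z,\eps)$ whose derivatives are bounded by powers of $Z$. By Taylor's formula they equal the right sides of \eqref{defects}, truncated at order $K$, up to $\cO(\eps^{K+1}Z^C)$. These points lie within distance $C\eps Z$ of the unperturbed domain $\Omega_j$. So \eqref{total} and Taylor's formula in $x$ show that the truncated right sides are also $\cO(\eps^{K+1}Z^C)$. On the rest of the full side, the inner terms are $\cO(\eps^\infty)$ and only the outer parts remain. They obey the same bound.

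On $\cV_j$, the upper bounds follow from (a). Using $\omega_j'+\omega_j^2=2F_j(U^2)$, we find
\[
R_j=\big(1-\vartheta(z/Z)^2\big)F_j(U^2(\hat z))+O(1/Z),
\]
and the first term is nonnegative by Assumption \ref{ass:wells}.

(c) By (a), $M^1=\cO(1)$. For $|z|\leq Z$, $M^1$ equals the matrix in \eqref{balance} up to $\cO(\eps\wt^C)$. For $D_BM^1$ we differentiate \eqref{balance} in $t$.

(d) Let $b_j^0$ be the part of $\nabla\Phi_j^\eps-B$ orthogonal to $n$. Since $B\cdot n=-\partial_ts$, the normal part is $\sK_j^0[D_\eps]+O(s)$, and $\sK_j^0[D_\eps]=O(\eps)$ in $C^\infty$. With (a), we get $b_j-b_j^0=\cO(\eps\wt^C)$ for $|z|\leq2Z$. Finally
\[
\big(D_Bb_j^0-(b_j^0\cdot\nabla)B\big)\cdot\nabla s=D_B(b_j^0\cdot\nabla s)-b_j^0\cdot\nabla(D_Bs)=0.\qedhere
\]
\end{proof}

\section{The linearized system}\label{sec:lin}
The linearization of \eqref{NLS} at $\Psi$ is
\begin{equation}\label{lin}
i\hbar\partial_t\eta_j=-\frac\eps2\Delta\eta_j+V_j\eta_j+\frac1\eps F_j(a^2)\eta_j+\frac2\eps\sum_kF_{jk}(a^2)\Psi_j\,\mathrm{Re}(\overline{\Psi_k}\eta_k).
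\end{equation}
A direct estimate allows growth like $\exp(Ct\eps^{-3/2})$. We prove that the growth is at most polynomial in $1/\eps$.

\begin{Thm}\label{thm:lin}
For each integer $m\geq1$ there is an exponent $\kappa_m$, depending only on $m$, such that the solutions of \eqref{lin} satisfy
\[
\|\eta(t)\|_{H^m}\leq C\eps^{-\kappa_m}\|\eta(t_0)\|_{H^m},\qquad 0\leq t_0\leq t\leq T.
\]
\end{Thm}
It suffices to consider smooth solutions. Below, $\|\cdot\|$ is the norm of $L^2(\T^d)$, and $|h|_r$ is the norm of $H^r(\Gamma)$.

\subsection{The energy in the moving frame}
Write $\eta_j=w_je^{i\phi_j/\hbar}$ and $w=p+iq$. With $\mathcal D_j=\partial_t+\nabla\phi_j\cdot\nabla+\frac12\Delta\phi_j$, equation \eqref{lin} becomes
\begin{equation}\label{pq}
\hbar\mathcal D_jp_j=L^-_jq_j,\qquad\hbar\mathcal D_jq_j=-(L^+p)_j,
\end{equation}
where
\[
L^+=-\frac\eps2\Delta+\frac1\eps M(U(\hat z))+M^1,\qquad L_j^-=-\frac\eps2\Delta+\frac1\eps F_j(a^2)-\mu_j.
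\]
The phase perturbation is $\theta_j=\hbar q_j/a_j$, and we set $X_j=a_j\nabla\theta_j$. Since $L_j^-a_j=\eps^{-1}R_ja_j$,
\begin{equation}\label{Lminus}
L_j^-q_j=-\frac{\hbar}{2a_j}\Div(a_jX_j)+\frac{R_j}\eps q_j,\qquad
\langle L_j^-q_j,q_j\rangle=\frac12\|X_j\|^2+\frac1\eps\int R_jq_j^2.
\end{equation}
Our energy is
\begin{equation}\label{Q}
\cQ=\langle L^+p,p\rangle+\sum_j\Big(\langle L_j^-q_j,q_j\rangle+2\int p_j\,b_j\cdot X_j+\hbar\int S_jp_jq_j\Big).
\end{equation}
Using $\mathcal D_ja_j=\frac12S_ja_j$ and $\nabla\phi_j=B+b_j$, we rewrite \eqref{pq} as
\begin{equation}\label{ham}
\begin{aligned}
\frac\hbar{a_j}(D_B+\Div B)(a_jp_j)&=L_j^-q_j-\frac\hbar{a_j}\Div(a_jp_jb_j)+\frac\hbar2S_jp_j=\frac12\frac{\delta\cQ}{\delta q_j},\\
a_jD_B\theta_j&=-(L^+p)_j-b_j\cdot X_j-\frac\hbar2S_jq_j=-\frac12\frac{\delta\cQ}{\delta p_j}.
\end{aligned}
\end{equation}
The left sides are $\hbar\partial_tp_j$ and $\hbar\partial_tq_j$ plus transport terms. When $\cQ$ is differentiated in time, the contributions of the two right sides cancel. So $d\cQ/dt$ \emph{may be computed as if}
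\begin{equation}\label{transport}
(D_B+\Div B)(a_jp_j)=0,\qquad D_B\theta_j=0.
\end{equation}
Since $D_B\hat z=0$, we also have $D_Ba_j=(D_B\ell_j)a_j$.

\subsection{The amplitude}
Let
\[
\cQ_*(p,\tilde p)=\int\frac\eps2\nabla p:\nabla\tilde p+\frac1\eps M(U(\hat z))p\cdot\tilde p,\qquad\cQ_*(p)=\cQ_*(p,p).
\]
If the scalar functions $\xi_0,\xi_1$ satisfy $\xi_0^2+\xi_1^2=1$, then
\begin{equation}\label{IMS}
\cQ_*(\xi_0p)+\cQ_*(\xi_1p)=\cQ_*(p)+\frac\eps2\int(|\nabla\xi_0|^2+|\nabla\xi_1|^2)|p|^2.
\end{equation}
The translation mode of the wall is $Y=\partial_s[U(\hat z)]$. It is supported in $|z|\leq2Z$, and $|Y|\leq C\eps^{-1}e^{-c|z|}$. Functions on $\Gamma$ are extended to be independent of $s$.

\begin{Lem}\label{lem:amp}
There is $C_0$ such that $\|p\|_+^2=\cQ_*(p)+C_0\eps\|p\|^2$ defines a Hilbert norm on $H^1$. Every $p$ can be written $p=hY+p^\perp$, with $h\in H^1(\Gamma)$ and
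\begin{equation}\label{decomp}
\eps\|p\|^2+|h|_1^2+\eps\|\nabla p^\perp\|^2+\eps^{-1}\|p^\perp\|^2\leq C\|p\|_+^2.
\end{equation}
If $A$ is balanced, then
\begin{equation}\label{bal}
\Big|\int Ap\cdot p\Big|+\eps\|p\|^2\leq C\big(|h|_0+\eps\|p\|_+\big)\|p\|_+.
\end{equation}
\end{Lem}
\begin{proof}
Apply \eqref{IMS} with $\xi_0=\xi_0(s)$ equal to $1$ for $|s|\leq\delta_0$ and supported in $|s|<2\delta_0$. Since $M(A_k)>0$,
\[
\cQ_*(\xi_1p)\geq c\big(\eps\|\nabla(\xi_1p)\|^2+\eps^{-1}\|\xi_1p\|^2\big).
\]
Write $dx=\mathcal J\,ds\,dA(y)$, where $\mathcal J=1+O(s)$, and extend $u=\mathcal J^{1/2}\xi_0p$ by zero to $\Gamma\times\R$. Let $\nabla_\tau$ be the part of the gradient orthogonal to $n$. We integrate by parts in $s$ and use $U(\hat z)=U(z)+O(\eps^\infty)$. This gives
\[
\cQ_*(\xi_0p)=\int_\Gamma\int_\R\Big(\frac\eps2|\partial_su|^2+\frac1\eps M(U(z))u\cdot u\Big)ds\,dA+\frac\eps2\|\xi_0\nabla_\tau p\|^2+O(\eps\|p\|^2).
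\]
Set $h=\sigma^{-1}\int u\cdot U'(z)\,ds$ and $u^\perp=u-\eps^{-1}hU'(z)$. Then $u^\perp\perp U'$ for each $y$. By \eqref{gap}, the double integral is at least
\[
c\iint\big(\eps|\partial_su^\perp|^2+\eps^{-1}|u^\perp|^2\big)\,ds\,dA.
\]
The Cauchy--Schwarz inequality gives $|h|_1^2\leq C\eps(\|\xi_0\nabla_\tau p\|^2+\|p\|^2)$. Finally,
\[
p^\perp:=p-hY=\xi_0\mathcal J^{-1/2}u^\perp+\xi_1^2p+h\big(\eps^{-1}\xi_0\mathcal J^{-1/2}U'(z)-Y\big).
\]
The last bracket, and $\eps\partial_s$ of it, are $O(e^{-c|z|})$. This bounds $p^\perp$ and the normal derivative of $p^\perp-\xi_1^2p$. The tangential derivative of the latter is $\xi_0^2\nabla_\tau p-Y\nabla_\tau h$. We obtain \eqref{decomp} once $C_0$ is large.

If $A$ is balanced, then $\int AY\cdot Y\,\mathcal J\,ds=O(1)$, because the term of order $1/\eps$ vanishes. The remaining terms in \eqref{bal} are bounded using $\|hY\|\leq C\eps^{-1/2}|h|_0$ and $\|p^\perp\|\leq C\eps^{1/2}\|p\|_+$.
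\end{proof}

We record some consequences. By \eqref{decomp},
\begin{equation}\label{easy}
|\cQ_*(p,\tilde p)|\leq C\|p\|_+\|\tilde p\|_+,\qquad\|p\|_{L^1}+\eps^{-1/2}\|p\|_{L^2(\cV_j)}\leq C\|p\|_+.
\end{equation}
Moreover,
\begin{equation}\label{mult}
\|fp\|_+\leq C\|p\|_+
\end{equation}
if $f$ is a scalar function bounded in $C^1$, or a matrix field which is $\cO(\eps\wt^C)$. In the first case, use \eqref{IMS} with $\xi_0$ a small multiple of $f$. In the second, use $\|fp\|_+^2\leq C(\eps\|\nabla(fp)\|^2+\eps^{-1}\|fp\|^2)$ and insert $p=hY+p^\perp$. The factor $\eps$ in $f$ cancels the factor $\eps^{-1}$ in $Y$.

The energy does not control the low frequencies of $h$. For these we use
\[
\cW=\|a_1p_1\|_{H^{-d-1}(\T^d)}\leq C\|p\|_+.
\]
Let $\zeta\in C^\infty(\Gamma)$. We have $\int U_1(\hat z)Y_1\,ds=-\varrho_1/2+O(\eps^\infty)$, so
\[
\int a_1p_1\,\xi_0\zeta=-\frac{\varrho_1}2\int_\Gamma h\zeta+O\big(\sqrt\eps\,\|p\|_+|\zeta|_0\big).
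\]
Hence $|h|_{-d-1}\leq C(\cW+\sqrt\eps\|p\|_+)$. We interpolate with $|h|_1\leq C\|p\|_+$. For every $\tau>0$ and all small enough $\eps$, this gives
\begin{equation}\label{interp}
|h|_0\leq\tau\|p\|_++C_\tau\cW.
\end{equation}

\subsection{The phase}
\begin{Lem}\label{lem:phase}
We have $\|X_j\|^2+\eps^{-1}\|q_j\|^2_{L^2(\cV_j)}\leq C\big(\langle L_j^-q_j,q_j\rangle+C\eps^{K-2}\|q_j\|^2\big)$.
\end{Lem}
\begin{proof}
Take $j=1$ and drop the index. The potential of $L^-$ is at least $c_1/\eps$ where $\hat z\geq Z/2$, for some $c_1>0$, and it is $O(1/\eps)$ everywhere. Let $c^2=c_1/2$ and $\zeta=\min(1,e^{c(\hat z-Z)})$. Then $\zeta=1$ on $\cV$, $\zeta=O(\eps^\infty)$ where $\hat z\leq Z/2$, and $|\nabla\zeta|\leq c\zeta/\eps$. We apply \eqref{Lminus} to $\zeta q$:
\[
\frac{c_1}\eps\|\zeta q\|^2-O(\eps^\infty)\|q\|^2\leq\langle L^-(\zeta q),\zeta q\rangle\leq\|X\|^2+\frac{c_1}{2\eps}\|\zeta q\|^2+\frac1\eps\int R_+q^2.
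\]
Here $R_\pm$ are the positive and negative parts of $R$. By \eqref{Lminus} again,
\[
\|X\|^2+\frac1\eps\int R_+q^2\leq2\langle L^-q,q\rangle+\frac2\eps\int R_-q^2.
\]
By Proposition \ref{prop:app}(b), the last term is at most $C(\eps Z)^{-1}\|q\|^2_{L^2(\cV)}+C\eps^{K-2}\|q\|^2$. Its first part is absorbed because $Z\to\infty$.
\end{proof}

\subsection{The slip term}
The Cauchy--Schwarz inequality bounds $\int p_j\,b_j\cdot X_j$ only by $\eps^{-1/2}\|p\|_+\|X_j\|$. The next lemma removes this loss.

\begin{Lem}\label{lem:slip}
Let $b$ be almost tangential and $2\eps Z\leq\delta\leq\delta_0/2$. Then
\[
\Big|\int p_j\,b\cdot X_j\Big|\leq C\big(\delta^{1/2}\|p\|_++\delta^{-1/2}|h|_0\big)\|X_j\|,
\]
with $C$ independent of $\delta$.
\end{Lem}
\begin{proof}
We replace $p_j$ by $hY_j$, then $b$ by $b^0$, and then $X_j$ by $e^{-\ell_j}X_j=U_j(\hat z)\nabla\theta_j$. By \eqref{decomp} and the decay of $Y$, each replacement costs at most $C\sqrt\eps\|p\|_+\|X_j\|$.

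Put $r=U_j(\hat z)^2$ and $\tilde h=\vartheta(s/\delta)h$. We are left with $\frac12\int\tilde h\,(n\cdot\nabla r)(b^0\cdot\nabla\theta_j)$. Since $b^0\cdot\nabla r=0$, this integral does not change if $n\otimes b^0$ is replaced by the antisymmetric tensor $\Xi=n\otimes b^0-b^0\otimes n$. It therefore equals
\[
\frac12\sum_{k,l}\int\tilde h\,\Xi^{kl}\,\partial_kr\,\partial_l\theta_j=-\frac12\sum_{k,l}\int r\,\partial_k(\tilde h\,\Xi^{kl})\,\partial_l\theta_j.
\]
The second derivatives of $\theta_j$ have cancelled by antisymmetry. To conclude, we note that $r|\nabla\theta_j|\leq C|X_j|$ and $\|\tilde h\|_{H^1(\T^d)}\leq C(\delta^{1/2}|h|_1+\delta^{-1/2}|h|_0)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lin}}
Define
\[
\cN^2=\|p\|_+^2+\sum_j\Big(\|X_j\|^2+\eps^{-1}\|q_j\|^2_{L^2(\cV_j)}\Big)+\eps^4\|w\|^2.
\]
Since $X_j=\hbar(\nabla q_j-q_j\nabla\log a_j)$, Proposition \ref{prop:app}(a) and \eqref{decomp} give
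\begin{equation}\label{equiv}
c\,\eps^3\|w\|_{H^1}\leq\cN\leq C\eps^{-1/2}\|w\|_{H^1}.
\end{equation}

\noindent\underline{Step one:} coercivity.
On $\cV_j$ we use $S_j=\cO(\eps^{-1})$ and \eqref{easy}. Outside $\cV_j$ we use $S_j=\cO(\eps^{K-1})$ and $\|w\|\leq\eps^{-2}\cN$. We treat $R_j$ in the same way, and obtain
\begin{equation}\label{residuals}
\hbar\int(|S_j|+|D_BS_j|)|p_jq_j|\leq C\sqrt\eps\,\cN^2,\qquad\frac1\eps\int(|R_j|+|D_BR_j|)q_j^2\leq C\cN^2.
\end{equation}
Now apply \eqref{bal} to $M^1$, Lemma \ref{lem:phase}, and Lemma \ref{lem:slip} with a small fixed $\delta$. This yields
\[
c\,\cN^2-C|h|_0\,\cN\leq\cQ+\eps^4\|w\|^2\leq C\cN^2.
\]
By \eqref{interp}, there is $C_1$ such that $\mathcal E=\cQ+\eps^4\|w\|^2+C_1\cW^2$ satisfies
\begin{equation}\label{coercive}
c\,\cN^2\leq\mathcal E\leq C\cN^2.
\end{equation}

\noindent\underline{Step two:} the bound $|d\cQ/dt|\leq C\cN^2$.
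We differentiate each term of \eqref{Q} according to \eqref{transport}. Put $f=\Div B$ and $G=\diag(D_B\ell_j)$, so that $D_Bp=-(f+G)p$. Both $f$ and $G$ satisfy \eqref{mult}.

Since $D_B\hat z=0$, the derivative of $\cQ_*(p)$ is
\[
\int f\Big(\frac\eps2|\nabla p|^2+\frac1\eps M(U(\hat z))p\cdot p\Big)-\eps\sum_j\int\nabla p_j\cdot(\nabla B)\nabla p_j-2\cQ_*\big(p,(f+G)p\big).
\]
The first term equals $\cQ_*(p,fp)+\frac\eps4\int|p|^2\Delta f$. So the first and third terms are $O(\|p\|_+^2)$, by \eqref{easy} and \eqref{mult}. By \eqref{frame}, the second term involves only $\nabla_\tau p=Y\nabla_\tau h+\nabla_\tau p^\perp$ for $|s|\leq2\delta_0$. Elsewhere $p=p^\perp$. Hence it is $O(\|p\|_+^2)$ by \eqref{decomp}.

The derivative of $\int M^1p\cdot p$ is $\int Ap\cdot p$ with $A=D_BM^1-fM^1-2M^1G$. This field is balanced, so \eqref{bal} applies.

We have $D_BX_j=(D_B\ell_j)X_j-(\nabla B)^TX_j$. So the derivative of $\|X_j\|^2$ is $O(\|X_j\|^2)$. The terms containing $R_j$ and $S_j$ are covered by \eqref{residuals}.

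Finally, $\int p_j\,b_j\cdot X_j=\int(a_jp_j)\,b_j\cdot\nabla\theta_j$, and $D_B(b_j\cdot\nabla\theta_j)=\dot b_j\cdot\nabla\theta_j$. The derivative of this term is thus $\int p_j\,\dot b_j\cdot X_j$. It is $O(\cN^2)$ by Proposition \ref{prop:app}(d) and Lemma \ref{lem:slip}.

\noindent\underline{Step three:} the lower order terms.
The first equation of \eqref{ham} and \eqref{Lminus} give
\[
\partial_t(a_1p_1)=-\Div\big(a_1p_1\nabla\phi_1+\tfrac12a_1X_1\big)+\hbar^{-3}a_1R_1q_1+\tfrac12a_1S_1p_1.
\]
The products $a_1R_1$ and $a_1S_1$ are $O(\eps^{K-1})$ everywhere. Using $L^1\subset H^{-d}$ and \eqref{easy}, we get $|d\cW^2/dt|\leq C\cN^2$.

In \eqref{pq}, the operator $\mathcal D_j-\partial_t$ is skew-adjoint, and $L^+-L^-$ is a multiplication operator of size $O(1/\eps)$. Therefore
\[
\eps^4\Big|\frac d{dt}\|w\|^2\Big|\leq C\eps^{5/2}\|p\|\|q\|\leq C\cN^2.
\]

\noindent\underline{Step four:} conclusion.
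We have shown $d\mathcal E/dt\leq C\mathcal E$. So $\cN(t)\leq C\cN(t_0)$ by \eqref{coercive}. Multiplication by $e^{\pm i\phi_j/\hbar}$ has norm $O(\eps^{-1/2})$ on $H^1$. With \eqref{equiv}, this proves the case $m=1$, with $\kappa_1=9/2$.

If $|\nu|=m$, then $\partial^\nu\eta$ solves \eqref{lin} with a source, which comes from differentiating the coefficients of order zero. After division by $\hbar$, the $H^1$ norm of this source is at most $C\eps^{-m-5/2}\|\eta\|_{H^m}$. Duhamel's formula and induction give the result, with $\kappa_{m+1}=\kappa_m+m+7$.\qed

\section{Nonlinear stability}\label{sec:nl}
\begin{Thm}\label{thm:main}
Suppose that Assumptions \ref{ass:wells} and \ref{ass:wall} hold, and take a smooth interface flow on $[0,T]$. Let $m>d/2$ be an integer, $A\geq\kappa_m+m+3$ and $K\geq A+\kappa_m+m+4$. If $\hbar$ is admissible and small enough, and
\[
\|\psi(0)-\Psi(0)\|_{H^m}\leq\eps^{A+\kappa_m+1},
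\]
then the solution of \eqref{NLS} exists on $[0,T]$, and $\sup_{t\leq T}\|\psi(t)-\Psi(t)\|_{H^m}\leq\eps^A$.
\end{Thm}
\begin{proof}
Since $H^m$ is an algebra, the solution exists as long as its $H^m$ norm stays finite. The difference $\eta=\psi-\Psi$ solves \eqref{lin} with two sources, which we divide by $\hbar$.

The first source is \eqref{error}. Its $H^m$ norm is $O(\eps^{K-m-3})$, by Proposition \ref{prop:app}(a) and (b). The second is the Taylor remainder of the nonlinearity. We have $\|\Psi\|_{L^\infty}\leq C$ and $\|\Psi\|_{H^m}\leq C\eps^{-m}$. So Moser's estimate bounds it by $C\eps^{-m-2}\|\eta\|_{H^m}^2$ while $\|\eta\|_{H^m}\leq1$.

As long as $\|\eta\|_{H^m}\leq\eps^A$, Theorem \ref{thm:lin} and Duhamel's formula give
\[
\|\eta(t)\|_{H^m}\leq C\eps^{-\kappa_m}\big(\eps^{A+\kappa_m+1}+\eps^{K-m-3}+\eps^{2A-m-2}\big)\leq C\eps^{A+1}.
\]
For small $\eps$ this improves the assumed bound, and a continuity argument ends the proof.
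\end{proof}

\section{Consequences}\label{sec:cons}
\begin{proof}[Proof of Theorems \ref{thm:GP} and \ref{thm:CQ}]
Both models satisfy our assumptions, by Subsection \ref{sec:examples}. We apply Theorem \ref{thm:main}, and set $\Psi_0^\hbar=\Psi(0)$ and $\kappa=2(A+\kappa_m+1)$. Replacing $\psi$ by $\Psi$ changes $\rho_j$, $J_j$ and $e$ by $O(\eps^{A-2})=O(\eps)$ in $L^1$. So it suffices to treat $\Psi$.

By Proposition \ref{prop:app}(a), both $a_j-U_j(\hat z)$ and $a_j(\nabla\phi_j-v_j)$ are $O(\eps)$. The interface of $D_\eps$ is $O(\eps)$-close to $\Gamma_t$ in $C^1$, and $U$ converges exponentially. Hence $\|U_j(\hat z)^2-\varrho_j\mathbf 1_{\Omega_j}\|_{L^1}=O(\eps)$. Since the current of $\Psi_j$ is $a_j^2\nabla\phi_j$, this proves \eqref{conv1}.

Next, $\nabla(a-U(\hat z))=O(1)$, and $\nabla W(U)$ decays exponentially. Using $W(U)=\frac12|U'|^2$, we find
\[
e=\eps^{-1}|U'(\hat z)|^2+O\big(e^{-c|\hat z|}+\eps\big).
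\]
We integrate against $\zeta$ in the coordinates $(y,s)$ and obtain \eqref{conv2}.
\end{proof}

\appendix
\section{The wall of an immiscible mixture}\label{app:wall}
We check Assumption \ref{ass:wall} for \eqref{GP}. This is known, see \cite{ABCP}; we include the short argument for general coefficients.

In the closed positive quadrant, $W$ is nonnegative, tends to infinity at infinity, and vanishes only at $A_1$ and $A_2$. We minimize $\int\frac12|u'|^2+W(u)$ over paths from $A_1$ to $A_2$. Taking absolute values of the components, we may restrict to paths in the quadrant. Translate a minimizing sequence $u_l$ so that $u_l(0)$ is equidistant from $A_1$ and $A_2$. A subsequence converges locally uniformly to a path $U$ whose energy is at most the infimum. Having finite energy, $U$ tends to one of the $A_k$ at each end.

Suppose that $U(+\infty)=A_1$. Then $u_l(R)$ is arbitrarily close to $A_1$ when $R$, and then $l$, are large. Replace $u_l$ on $(-\infty,R]$ by a short segment starting at $A_1$. This saves a fixed amount of energy, because $u_l(0)$ is far from $A_1$, and we have a contradiction. So $U(+\infty)=A_2$, and in the same way $U(-\infty)=A_1$.

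Thus $U$ is a minimizer. It solves the Euler--Lagrange equation, and $\cL\geq0$. Each $U_j$ is a nonnegative, nontrivial solution of a linear equation of second order, so $U_j>0$. In particular $M_{12}(U)=2g_{12}U_1U_2>0$.

Let $u\in\ker\cL$. Replacing $u$ by $(|u_1|,-|u_2|)$ does not increase the quadratic form, so this pair also lies in the kernel. Hence $-\frac12|u_1|''+M_{11}|u_1|=M_{12}|u_2|\geq0$. By the strong maximum principle, $u_1(0)=0$ forces $u_1\equiv0$, and then $u_2\equiv0$. So the kernel has dimension at most one. It contains $U'$.

\section{The linearized interface problem}\label{app:lin}
\begin{Lem}\label{lem:linEuler}
Take a smooth interface flow and smooth $f_j,g_j,g,b$. If $I=\{1,2\}$, assume \eqref{compat}. Then \eqref{linEuler} has a solution with $h$ smooth on $[0,T]\times\Sigma$ and $\varphi_j$ smooth on $[0,T]\times\T^d$.
\end{Lem}
\begin{proof}
It is enough to find $\varphi_j$ smooth up to the boundary of $\Omega_j$, and then to extend it.

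\noindent\underline{Step one:} reduction to the interface.
Let $D_j^\sharp h=D_jh+(\Div_\Gamma v_j)h$. The transport formula gives $\int_\Gamma D_j^\sharp h=\frac d{dt}\int_\Gamma h$. So the Neumann problem for $\varphi_j$ is solvable exactly when
\[
\frac d{dt}\int_\Gamma h=\iota_j\int_{\Omega_j}f_j-\int_\Gamma g_j.
\]
By \eqref{compat}, the right side does not depend on $j$. We choose one such $h$, solve the Neumann problems, and subtract. We may thus assume $f_j=g_j=0$, and look for $h$ with mean zero.

Let $\Pi$ be the projection onto constants in $L^2(\Gamma_t)$. Let $N_j$ be the Neumann-to-Dirichlet map of $\Omega_j(t)$ on functions of mean zero, extended as the identity on constants. It is a smooth family of positive self-adjoint elliptic pseudodifferential operators of order $-1$ \cite[Chapter 7]{Tay}. The same is true of $N=\sum_j\varrho_jN_j$. Put
\[
Eh=\sum_j\varrho_jD_jN_jD_j^\sharp h-\sigma\Delta_\Gamma h-bh.
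\]
It suffices to find $h$ with $\Pi h=0$ and $(1-\Pi)(Eh+g)=0$. Indeed, we then take $\varphi_j$ harmonic with trace $\iota_jN_jD_j^\sharp h$, and add a function of time to $\varphi_1$ to satisfy the last equation of \eqref{linEuler}. Both conditions on $h$ follow if
\begin{equation}\label{reduced}
(1-\Pi)Eh+\frac{\sum_j\varrho_j}{|\Gamma_t|}\frac{d^2}{dt^2}\int_{\Gamma_t}h=-(1-\Pi)g,\qquad h(0)=\partial_th(0)=0.
\end{equation}

\noindent\underline{Step two:} the form of the equation.
On $\Sigma$ we have $D_j=\partial_t+T_j$, where $T_j$ is a real vector field. The left side of \eqref{reduced} is $N\partial_t^2h+E_0\partial_th+E_2h$. Here $E_0$ has order $0$, and it has the same principal symbol as $2\sum\varrho_jN_jT_j$, which is imaginary. Also $E_2=-\sigma\Delta_\Gamma+\sum\varrho_jT_jN_jT_j$ up to order $0$. Setting $u=N^{1/2}h$, we obtain
\begin{equation}\label{second}
\partial_t^2u+\mathcal A_1\partial_tu+\mathcal A_3u=\tilde g.
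\end{equation}
The operator $\mathcal A_1$ has order $1$, and $\mathcal A_1+\mathcal A_1^*$ has order $0$. The operator $\mathcal A_3$ has order $3$ and a positive principal symbol, and $\mathcal A_3-\mathcal A_3^*$ has order $1$. Adjoints are taken in $L^2(\Gamma_t)$.

\noindent\underline{Step three:} energy estimates.
For $C$ large, $\mathcal S=\frac12(\mathcal A_3+\mathcal A_3^*)+C$ is positive and elliptic. For $k\in\Z$, the quantity
\[
e_k=\langle\mathcal S^k\partial_tu,\partial_tu\rangle+\langle\mathcal S^{k+1}u,u\rangle
\]
is equivalent to $|\partial_tu|_{3k/2}^2+|u|^2_{3(k+1)/2}$. The operators $\partial_t(\mathcal S^k)$ and $\mathcal S^k\mathcal A_1+\mathcal A_1^*\mathcal S^k$ have order $3k$, and $\mathcal A_3-\mathcal S$ has order $1$. Hence $|e_k'|\leq C(e_k+|\tilde g|_{3k/2}^2)$.

The formal adjoint of \eqref{second} has the same form, so it obeys the same estimates backward in time. The duality argument of \cite[Section 23.1]{Ho} now gives a unique solution with zero initial data, which belongs to every Sobolev space. By the equation it is smooth in time as well.
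\end{proof}

\end{document}
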